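# A Relative Smoothness Approach to the Round Complexity of LOCC

Claude

*Autonomous unpublished manuscript*

## Abstract

Local operations and classical communication (LOCC) is the standard model of how separated parties act on a shared quantum system. It places no limit on the number of rounds, and some tasks keep improving as rounds are added. In this paper, we show that polynomially many rounds suffice for approximation. Every bipartite channel in the closure of LOCC is within diamond distance $\varepsilon$ of a protocol with $O(d^2\varepsilon^{-1}\log(d/\varepsilon))$ rounds, where $d$ is the smaller input dimension. For more parties, the bound grows polynomially in their number. The proof treats rounds as steps of an alternating optimization, which we analyze using smoothness relative to a log-determinant kernel. We give two applications. Approximating the optimal success probability of LOCC state discrimination to inverse-polynomial accuracy is PSPACE-complete. The zero-error information complexity of a function on $\mathcal X\times\mathcal Y$ is attained within $\varepsilon$ in $\tilde O(\min\{|\mathcal X|,|\mathcal Y|\}/\varepsilon)$ rounds, an exponential improvement on the bound of Braverman and Schneider.

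## 1 Introduction

Many quantities in quantum information theory are defined by optimizing over LOCC protocols. Examples include the success probability of local state discrimination and the fidelity of entanglement transformations. Protocols with $r$ rounds form a compact set, but the union over all $r$ is not closed, even for two qubits [1]. Compactness shows that some number of rounds approximates every protocol to within $\varepsilon$, but gives no estimate of this number. To our knowledge, no computable estimate was available, so optimal LOCC values were not known to be computable in general. We give a polynomial estimate and determine the complexity of the optimization problem.

First, we write the optimal $r$-round value as the $r$-th iterate of an alternating optimization. Our analysis follows the viewpoint that He, Saunderson and Fawzi [2] developed for Blahut-Arimoto algorithms. They derive convergence rates from relative smoothness [3, 4], and they handle curvature that blows up at singular states by using the negative log-determinant as the kernel. Our iteration is not itself mirror descent, but the same principle applies. After averaging and smoothing, the iterates fail to be concave in each party's variable only by a term that is smooth relative to a log-determinant kernel, with a small constant. This gives a sublinear rate.

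Second, a protocol with polynomially many rounds can be optimized in polynomial space. We prove a matching hardness result by forcing LOCC protocols to simulate interactive proofs.

### 1.1 Related Work

Most results on rounds in LOCC are lower bounds. Xin and Duan [5] found states whose perfect discrimination needs a number of rounds linear in the dimension. Chitambar [6] found transformations that need infinitely many rounds. Decompositions into weak measurements have been used to bound the performance of all LOCC protocols on particular tasks [7, 8, 9]. On the computational side, Gurvits [10] showed that weak membership for separable states is NP-hard.

The classical counterpart of our iteration appears in the work of Aumann and Hart [11] on bi-martingales and of Ma and Ishwar [12] on interactive source coding. Braverman, Garg, Pankratov and Weinstein [13] showed that the $r$-round information complexity of AND converges at rate $\Theta(1/r^2)$, and raised the question for general functions. Braverman and Schneider [14] proved that $(N/\varepsilon)^{O(N)}$ rounds suffice, where $N=|\mathcal X||\mathcal Y|$. This is the closest earlier result and the best general bound that we know.

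We borrow two further ideas. Smoothing an approximate solution of a Bellman equation to obtain an error bound is due to Krylov [15], and was developed for switching systems by Barles and Jakobsen [16]. Our conversion of channel problems into measurement problems uses teleportation in the manner of Buscemi [17].

### 1.2 Main Results

Theorem 4.1 shows that $O(m^3d^2\varepsilon^{-1}\log(md/\varepsilon))$ rounds approximate any $m$-party LOCC channel, where $d$ is the second largest input dimension. Theorem 5.1 shows that bipartite LOCC state discrimination is PSPACE-complete. Its proof also shows that the number of rounds cannot be $(d/\varepsilon)^{o(1)}$. Theorem 5.4 gives the bound for information complexity.

## 2 Preliminaries

### 2.1 Notation

We write $\mathbb H^d_+$ for the $d\times d$ positive semidefinite matrices, $\|\cdot\|_2$ for the Frobenius norm and $\|\cdot\|_\diamond$ for the diamond norm. Logarithms are natural, and implied constants are absolute. The depolarizing channel on $d\times d$ matrices is
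$$\mathcal D_t(X)=(1-t)X+t\operatorname{tr}[X]\,\mathbb I/d .$$
A function on a cone is *homogeneous* if $F(cA)=cF(A)$ for $c>0$. A homogeneous function is concave if and only if it is superadditive. A tuple $A=(A_1,\dots,A_m)$ is *definite* if all its entries are positive definite. We put $\mathbf I=(\mathbb I,\dots,\mathbb I)$.

### 2.2 LOCC Protocols

**Definition 2.1 (Protocol tree).** A protocol tree is a finite rooted tree whose nodes are labelled by tuples $A$ with $A_i\in\mathbb H^{d_i}_+$. Each internal node $A$ has a speaker $i$. The $i$-th entries of its children sum to $A_i$, and their other entries equal those of $A$. The number of rounds is the depth of the tree.

**Definition 2.2 (LOCC channel).** Fix finite-dimensional output spaces. A channel belongs to $\mathrm{LOCC}_r$ if it has the form
$$\mathcal N=\sum_\ell \mathcal E^\ell_1\otimes\cdots\otimes\mathcal E^\ell_m,\qquad (\mathcal E^\ell_i)^\dagger(\mathbb I)=A^\ell_i .$$
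Here the $\mathcal E_i^\ell$ are completely positive, and the $A^\ell$ are the leaves of a tree with root $\mathbf I$ and at most $r$ rounds. We write $\overline{\mathrm{LOCC}}$ for the closure of $\bigcup_r\mathrm{LOCC}_r$.

This agrees with the operational definition [1], in which one party measures and broadcasts in each round. Given a protocol, take $A_i$ to be the accumulated effect operator of party $i$. Conversely, the move from $A_i$ to a child $A_i'$ is implemented by the Kraus operator $(A_i')^{1/2}A_i^{-1/2}$ on the support of $A_i$, and a local channel is applied at the leaf. Instruments and measurements are included by placing the outcome in an output register.

## 3 Alternating Optimization and Relative Smoothness

We treat two cases together. In the *quantum case*, labels are as above. In the *classical case*, all labels and states are diagonal. For a density matrix $\rho$ on the inputs, the probability of reaching a node $A$ is
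$$w_\rho(A)=\operatorname{tr}[\rho\,(A_1\otimes\cdots\otimes A_m)].$$
This is linear in each entry, so it sums to one over the leaves of any tree with root $\mathbf I$.

**Definition 3.1 (Payoff).** A payoff is an upper semicontinuous function $V_0$ of the label that is homogeneous in each entry and satisfies $0\le V_0\le h\,w_\rho$ for some constant $h$.

Starting from a payoff, we optimize one party's message at a time. For $k\ge1$, let $i\in\{1,\dots,m\}$ satisfy $i\equiv k \pmod m$, and set
$$V_k(A)=\sup\Big\{\sum_x V_{k-1}(A_1,\dots,A_i^x,\dots,A_m)\;:\;A_i^x\succeq0,\ \sum_xA_i^x=A_i\Big\}. \tag{1}$$
The supremum is over finite decompositions. Let $V_\infty=\sup_kV_k$.

**Lemma 3.2.** *Each $V_k$ is a payoff, satisfies $V_k\ge V_{k-1}$, and is concave in $A_i$ for $i\equiv k\pmod m$. The supremum in (1) is attained with at most $d_i^2$ terms. Moreover, $V_\infty(A)$ is the supremum of $\sum_\ell V_0(A^\ell)$ over all trees with root $A$.*

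*Proof.* Homogeneity and the bound $h\,w_\rho$ pass from $V_{k-1}$ to $V_k$. The trivial decomposition gives monotonicity. Joining two decompositions gives superadditivity in $A_i$.

By homogeneity, optimally rescaling the nonzero terms of a decomposition is a bounded linear program with at most $d_i^2$ equality constraints. Hence $d_i^2$ terms suffice. Compactness then gives attainment and upper semicontinuity. Finally, any tree can be padded with trivial messages so that it follows the speaking order of (1). ∎

### 3.1 A Log-Determinant Kernel

A homogeneous function that is concave in every entry bounds the sum of its values over the leaves of any tree by its value at the root. Each $V_k$ is only guaranteed to be concave in one entry. We measure the failure of concavity in the others as follows.

**Definition 3.3 (Relative smoothness [3, 4]).** A function $f$ is $L$-smooth relative to a convex function $\varphi$ if $L\varphi-f$ is convex.

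For positive definite $d\times d$ matrices $A$ and $\sigma$, our kernel is
$$\varphi(A,\sigma)=-w\log\det(A\sigma/w),\qquad w=\operatorname{tr}[A\sigma]. \tag{2}$$
This is the negative log-determinant of the post-measurement state $A^{1/2}\sigma A^{1/2}/w$, weighted by its probability.

**Lemma 3.4.** *The kernel is nonnegative, symmetric, and homogeneous in each argument.*

*(a) For Hermitian $H$ and $c=\operatorname{tr}[H\sigma]/w$,*
$$\frac{d^2}{ds^2}\Big|_{s=0}\varphi(A+sH,\sigma)=w\,\|A^{-1/2}(H-cA)A^{-1/2}\|_2^2 .$$
*In particular, $\varphi$ is convex in each argument.*

*(b) If $A\succeq\eta\operatorname{tr}[A]\,\mathbb I/d$ and $\sigma\succeq\operatorname{tr}[\sigma]\,\mathbb I/(2d)$, then $\varphi(A,\sigma)\le w\,d\log(2d^2/\eta)$.*

*Proof.* The first claims follow from (2), since a density matrix has determinant at most one. For (a), let $\tilde H=A^{-1/2}HA^{-1/2}$ and let $u$ be the log-determinant in (2). Along the line we have
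$$w'=cw,\qquad u'=\operatorname{tr}\tilde H-dc,\qquad u''=-\operatorname{tr}\tilde H^2+dc^2 .$$
Hence $\varphi''=-2w'u'-wu''=w\operatorname{tr}[(\tilde H-c\mathbb I)^2]$. For (b), every eigenvalue of $A\sigma$ is at least $\eta\operatorname{tr}[A]\operatorname{tr}[\sigma]/(2d^2)\ge\eta w/(2d^2)$. ∎

Next we introduce a smoothing operator, which corresponds to a weak measurement. In the quantum case, let $G$ be a $d\times d$ matrix of independent standard complex Gaussians, and put $\kappa=d$. In the classical case, keep only the diagonal of $G$, and put $\kappa=1$. For $t\in(0,1/2]$, define
$$Z=\sqrt{1-t}\;\mathbb I+\sqrt{t/\kappa}\;G,\qquad \mathcal SF(A)=\mathbb E\,F(Z^\dagger AZ). \tag{3}$$
Both $\mathbb E Z^\dagger AZ$ and $\mathbb E ZAZ^\dagger$ equal $\mathcal D_t(A)$ in the quantum case, and both equal $A$ in the classical case. Since $A\mapsto Z^\dagger AZ$ is linear, $\mathcal S$ preserves concavity. It also turns a bound on the size of a function into relative smoothness.

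**Proposition 3.5.** *There is an absolute constant $C_0$ with the following property. Let $\sigma\succeq0$ be nonzero, and let $F$ be a homogeneous Borel function on positive definite matrices with $|F(A)|\le\operatorname{tr}[A\sigma]$. Then $\mathcal SF$ is $(C_0\kappa/t)$-smooth relative to $\varphi(\,\cdot\,,\mathcal D_{1/2}\sigma)$.*

*Proof.* See Appendix A. ∎

## 4 Round Complexity of LOCC

Let $m\ge2$. Number the parties so that $d_m$ is the largest input dimension, and put $d=\max_{i<m}d_i$.

**Theorem 4.1.** *For every $\mathcal N\in\overline{\mathrm{LOCC}}$ and $\varepsilon\in(0,1/2]$, there is $\mathcal M\in\mathrm{LOCC}_r$ with $\|\mathcal N-\mathcal M\|_\diamond\le\varepsilon$ and*
$$r=O\Big(\frac{m^3d^2}{\varepsilon}\log\frac{md}{\varepsilon}\Big).$$

**Remark 4.2.** The bound does not depend on $d_m$, on the output dimensions, or on the number of outcomes. If one of two parties holds a qubit, then $O(\varepsilon^{-1}\log(1/\varepsilon))$ rounds suffice, however large the other system is. For $m$ qubits, the bound is polynomial in $m$, although the total dimension is $2^m$.

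We first prove an estimate for arbitrary payoffs, and then deduce the theorem. From now on, $\mathcal S_i$ denotes (3) applied to the $i$-th entry, and $\mathcal S=\mathcal S_1\cdots\mathcal S_{m-1}$. The map $\mathcal D_\eta$ acts on every entry of a tuple.

**Proposition 4.3.** *Let $k$ be a multiple of $m$, and suppose that $V_\infty-V_k\le\delta\,w_\rho$ on definite tuples. Let $t,\eta\in(0,1/2]$ and let $T$ be a positive integer. Then every tree with root $\mathbf I$ and leaves $A^\ell$ satisfies*
$$\sum_\ell \mathcal SV_m(\mathcal D_\eta A^\ell)\;\le\;V_{k+(T+1)m}(\mathbf I)+\delta\,\frac{C_0\,m\kappa d}{tT}\log\frac{2d^2}{\eta}, \tag{4}$$
*where $\kappa=d$ in the quantum case and $\kappa=1$ in the classical case.*

*Proof.* For $i=1,\dots,m$, consider the averaged iterates
$$\bar V_i=\frac1T\sum_{j=0}^{T-1}V_{k+jm+i}.$$
By Lemma 3.2, $\bar V_i$ is concave in $A_i$. Monotonicity and a telescoping sum show that, on definite tuples,
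$$0\le\bar V_m-\bar V_i\le\frac{V_{k+Tm}-V_k}{T}\le\frac\delta T\,w_\rho. \tag{5}$$

Fix $i<m$, and let $\mathcal S_{-i}$ be the product of the other factors of $\mathcal S$. Then $\mathcal S_{-i}w_\rho=w_{\rho'}$ for some density matrix $\rho'$. We can therefore write
$$\mathcal S_{-i}w_\rho(A)=\operatorname{tr}[A_i\,\sigma_i(A)].$$
The matrix $\sigma_i(A)\succeq0$ does not depend on $A_i$, is linear in each other entry, and is nonzero on definite tuples. Define
$$\varphi_i(A)=\varphi\big(A_i,\mathcal D_{1/2}\sigma_i(A)\big),\qquad L=\frac{C_0\kappa\delta}{tT},\qquad \Phi=\mathcal S\bar V_m-L\sum_{i<m}\varphi_i .$$
By Lemma 3.4(a), each $\varphi_i$ is convex in every entry.

We claim that $\Phi$ is concave in every entry on definite tuples. For $A_m$, this follows from the concavity of $\bar V_m$. For $i<m$, write
$$\mathcal S\bar V_m=\mathcal S\bar V_i+\mathcal S_i\big[\mathcal S_{-i}(\bar V_m-\bar V_i)\big].$$
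The first term is concave in $A_i$. By (5) and Proposition 3.5, the second term is $L$-smooth relative to $\varphi_i$ as a function of $A_i$. This proves the claim.

Now discard the nodes of the tree that have a zero entry, and apply $\mathcal D_\eta$ to all remaining labels. The result is a tree of definite tuples with root $\mathbf I$. Since $\Phi$ is homogeneous and concave in each entry,
$$\sum_\ell\Phi(\mathcal D_\eta A^\ell)\le\Phi(\mathbf I)\le\mathcal S\bar V_m(\mathbf I).$$
The weight $\operatorname{tr}[A_i\mathcal D_{1/2}\sigma_i(A)]$ is multilinear and equals one at the root. Lemma 3.4(b) therefore gives $\sum_\ell\varphi_i(\mathcal D_\eta A^\ell)\le d\log(2d^2/\eta)$. Put $K=k+Tm$. Using $V_m\le\bar V_m\le V_K$, we obtain
$$\sum_\ell\mathcal SV_m(\mathcal D_\eta A^\ell)\le\mathcal SV_K(\mathbf I)+Lmd\log(2d^2/\eta).$$

It remains to remove the smoothing at the root. The function $V_{K+j}$ is concave in $A_j$, and $\mathbb EZ^\dagger Z=\mathbb I$. Jensen's inequality gives $\mathcal S_jV_{K+j-1}\le\mathcal S_jV_{K+j}\le V_{K+j}$ whenever $A_j=\mathbb I$. Applying this for $j=1,\dots,m-1$ shows that $\mathcal SV_K(\mathbf I)\le V_{K+m}(\mathbf I)$. ∎

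The error term in (4) is proportional to the current gap $\delta$. We use this to halve the gap repeatedly.

*Proof of Theorem 4.1.* A *test* consists of a state $\rho$ on the inputs and a finite-dimensional reference system, together with an operator $0\preceq W\preceq\mathbb I$ on the outputs and the reference. Its payoff is
$$V_0(A)=\max\big\{\operatorname{tr}[W(\mathcal E_1\otimes\cdots\otimes\mathcal E_m\otimes\mathrm{id})(\rho)]\;:\;\mathcal E_i^\dagger(\mathbb I)=A_i\big\},$$
where the maximum is over completely positive maps. This is upper semicontinuous by compactness. It satisfies $0\le V_0\le w_\rho$, where $w_\rho$ is defined using the input marginal of $\rho$. Let $\Delta_k$ be the supremum of $V_\infty(\mathbf I)-V_k(\mathbf I)$ over all tests. Then $\Delta_0\le1$.

For a definite tuple $A$, put $B=\bigotimes_iA_i^{1/2}$ and $\rho_A=B\rho B/w_\rho(A)$. Conjugation by the $A_i^{1/2}$ is a bijection from trees with root $\mathbf I$ to trees with root $A$. It shows that $V_k(A)/w_\rho(A)$ is the value of the $k$-th iterate at $\mathbf I$ for the test $(\rho_A,W)$. Hence $V_\infty-V_k\le\Delta_kw_\rho$ on definite tuples, and Proposition 4.3 applies whenever $\Delta_k\le\delta$.

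Take $\eta=t$. Consider any tree with root $\mathbf I$, and choose maps $\mathcal E_i^\ell$ attaining $V_0(A^\ell)$. The map $X\mapsto\mathcal E_i^\ell(\mathcal D_t(ZXZ^\dagger))$ has effect operator $Z^\dagger\mathcal D_t(A_i^\ell)Z$. Using these maps in the definition of $V_0$, with $Z=\mathbb I$ for party $m$, gives
$$\mathcal SV_m(\mathcal D_tA^\ell)\ge\operatorname{tr}[W(\mathcal E^\ell_1\otimes\cdots\otimes\mathcal E^\ell_m\otimes\mathrm{id})(\tilde\rho)].$$
Here $\tilde\rho$ is obtained from $\rho$ by $2m-1$ local applications of $\mathcal D_t$, so $\tilde\rho\succeq(1-t)^{2m-1}\rho$. The left side of (4) is therefore at least $\sum_\ell V_0(A^\ell)-2mt$. Taking suprema over trees and tests, we find that $\Delta_k\le\delta$ implies
$$\Delta_{k+(T+1)m}\le2mt+\delta\,\frac{C_0md^2}{tT}\log\frac{2d^2}{t}.$$

Choose $t=\delta/(8m)$ and $T=\lceil4C_0md^2t^{-1}\log(2d^2/t)\rceil$. The right side is then at most $\delta/2$, at a cost of $O(m^3d^2\delta^{-1}\log(md/\delta))$ further rounds. Summing over $\delta=1,\frac12,\frac14,\dots$ gives $\Delta_r\le\varepsilon/4$ for $r$ as stated.

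Finally, the linear functionals on channels defined by tests form a bounded convex set, since tests can be mixed using a flag in the reference system. Their supremum on a difference of channels is half the diamond norm. The $r$-round channels with the speaking order of (1) also form a bounded convex set, since the first speaker can toss a coin. The minimax theorem gives $\inf_{\mathcal M}\frac12\|\mathcal N-\mathcal M\|_\diamond\le\Delta_r$, where $\mathcal M$ ranges over these channels. ∎

## 5 Applications

### 5.1 Local State Discrimination

An ensemble is a list of positive semidefinite matrices $\rho_k$ on $\mathbb C^{d_1}\otimes\mathbb C^{d_2}$ whose traces sum to one. Its optimal success probability is
$$p_{\mathrm{LOCC}}=\sup\Big\{\sum_k\operatorname{tr}[M_k\rho_k]\;:\;(M_k)\text{ is an LOCC measurement}\Big\}.$$

**Theorem 5.1.** *The following promise problem is PSPACE-complete. The input is an ensemble with entries in $\mathbb Q[\mathrm i]$, a rational number $p$, and an integer $1/\varepsilon$ in unary. Decide whether $p_{\mathrm{LOCC}}\ge p+\varepsilon$ or $p_{\mathrm{LOCC}}\le p-\varepsilon$.*

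We first state the hardness result for channels. Let $J(\mathcal N)=\sum_{a,b}|a\rangle\langle b|\otimes\mathcal N(|a\rangle\langle b|)$ be the Choi operator.

**Proposition 5.2.** *For every language in PSPACE, one can compute from an instance, in polynomial time, a rational matrix $Q\succeq0$ and a rational number $\theta>0$ with the following properties. The dimensions, $\operatorname{tr}Q$ and $1/\theta$ are polynomially bounded, and both output dimensions are powers of two. The infimum of $\operatorname{tr}[QJ(\mathcal N)]$ over bipartite LOCC channels is zero for yes-instances and at least $\theta$ for no-instances.*

*Proof.* See Appendix B. ∎

**Remark 5.3.** Appendix B also gives LOCC channels with local dimensions $O(n)$ whose diamond distance from $\mathrm{LOCC}_{n-3}$ is at least $n^{-O(1)}$. The bound in Theorem 4.1 therefore cannot be replaced by $(d/\varepsilon)^{o(1)}$.

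*Proof of Theorem 5.1.* For membership, apply Theorem 4.1 to the channel that outputs the guess, and add a round in which the guess is announced. For the payoff $V_0(A)=\max_k\operatorname{tr}[\rho_k(A_1\otimes A_2)]$, this gives
$$V_r(\mathbf I)\le p_{\mathrm{LOCC}}\le V_r(\mathbf I)+\varepsilon/2$$
with $r$ polynomial. By Lemma 3.2, each round needs at most $d_i^2+1$ Kraus operators of size $d_i\times d_i$. The extra operator covers the kernel of the current effect. Stacked together, they form an isometry.

Each such isometry is within operator norm $\varepsilon/(8r)$ of a contraction whose entries lie on a dyadic grid with $O(\log(d_1d_2r/\varepsilon))$ bits. Making these replacements one level at a time changes the success probability by at most $\varepsilon/4$. Conversely, any contraction can be completed to an instrument without lowering the success probability. It therefore suffices to maximize over grid contractions at every node. A depth-first search does this exactly while storing only one path, so it uses polynomial space.

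For hardness, take $Q$ from Proposition 5.2. Let $D$ be the total output dimension, and let $P$ range over the $D^2$ Pauli operators on the outputs. Give each party an additional input register isomorphic to its output. As $(M_P)$ ranges over LOCC measurements on the enlarged inputs, the matrix
$$\frac1D\sum_P(\mathbb I\otimes P)M_P^{\top}(\mathbb I\otimes P)^\dagger \tag{6}$$
ranges over exactly the Choi operators of LOCC channels.

To see this, suppose first that the measurement is given. Each party locally prepares its additional register maximally entangled with its output. The parties then measure and apply $P$ to the outputs. This LOCC channel has Choi operator (6). Conversely, given $\mathcal N$, each party follows it by a Bell measurement on its output and its additional register. This gives $M_P^\top=(\mathbb I\otimes P)^\dagger J(\mathcal N)(\mathbb I\otimes P)/D$, for which (6) equals $J(\mathcal N)$.

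Now let $Q_P=[(\mathbb I\otimes P)^\dagger Q(\mathbb I\otimes P)]^\top/D$ and $\rho_P=(\operatorname{tr}[Q]\,\mathbb I-Q_P)/\Xi$, where $\Xi$ normalizes the ensemble. Then
$$\Xi\,p_{\mathrm{LOCC}}=\operatorname{tr}[Q]\operatorname{tr}[\mathbb I]-\inf_{\mathcal N}\operatorname{tr}[QJ(\mathcal N)].$$
Since $\Xi$ is polynomially bounded, the gap $\theta/\Xi$ is inverse polynomial. ∎

### 5.2 Information Complexity

Let $f$ be a function on $\mathcal X\times\mathcal Y$, and let $(X,Y)\sim\mu$. The information cost of a classical protocol with transcript $\Pi$ is $I(\Pi;X|Y)+I(\Pi;Y|X)$. The information complexity $\mathrm{IC}_\mu(f)$ is the infimum of this cost over finite protocols whose transcript determines $f$ on every input. Restricting to $r$ rounds gives $\mathrm{IC}^r_\mu(f)$.

**Theorem 5.4.** *Let $d=|\mathcal X|$ satisfy $2\le d\le|\mathcal Y|$, and let $h=\log(|\mathcal X||\mathcal Y|)$. For every $f$, $\mu$ and $\varepsilon\in(0,1/2]$, we have $\mathrm{IC}^r_\mu(f)\le\mathrm{IC}_\mu(f)+\varepsilon$ with*
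$$r=O\Big(d\,\Big(\frac1\varepsilon+\log h\Big)\log\frac{dh}\varepsilon\Big).$$

*Proof.* We use the classical case with $m=2$ and $\rho=\operatorname{diag}(\mu)$. A label is a pair of nonnegative vectors $(a,b)$, and it is reached with probability $a(x)b(y)$ on input $(x,y)$. Let $w=w_\rho(a,b)$, let $\nu=\mu ab/w$ be the posterior, and put
$$E(a,b)=w\,[\mathsf H_\nu(X|Y)+\mathsf H_\nu(Y|X)]\in[0,hw].$$
The information cost of a tree is $E(\mathbf I)-\sum_\ell E(a^\ell,b^\ell)$.

Let $V_0=E$ if $f$ is constant on $\operatorname{supp}a\times\operatorname{supp}b$, and let $V_0=0$ otherwise. The condition on supports is closed, so $V_0$ is a payoff. At a leaf where the condition fails, the parties can reveal their inputs in two more rounds, after which $E=0$. Thus
$$\mathrm{IC}^{k+2}_\mu(f)-\mathrm{IC}_\mu(f)\le V_\infty(\mathbf I)-V_k(\mathbf I).$$
Let $\Delta_k\le h$ be the supremum of the right side over $\mu$. Passing to the posterior shows that $V_\infty-V_k\le\Delta_kw_\rho$ on definite labels.

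The smoothing multiplies the entries $a(x)$ by independent variables $\xi_x$ with mean one and variance $2t-t^2$. The term $w\,\mathsf H_\nu(Y|X)$ is linear in $a$, so its expectation is unchanged. With $n_{xy}=\mu(x,y)a(x)b(y)$ and $n_y=\sum_xn_{xy}$, the other term is
$$\sum_yn_y\log n_y-\sum_{x,y}n_{xy}\log n_{xy}.$$
By Jensen's inequality, the first sum does not decrease in expectation. The second sum increases by $w\,\mathbb E[\xi\log\xi]\le w\operatorname{Var}\xi\le2tw$. Supports are almost surely unchanged, so $\mathcal SV_0\ge V_0-2t\,w_\rho$.

Each party can split off the mass added by $\mathcal D_\eta$ in one round. Hence $V_2(\xi\mathcal D_\eta a,\mathcal D_\eta b)\ge(1-\eta)^2V_0(\xi a,b)$, and the left side of (4) is at least $\sum_\ell V_0(a^\ell,b^\ell)-2t-2\eta h$.

Suppose $\Delta_k\le\delta\le h$. Choose $t=\min\{\delta,1\}/16$ and $\eta=\delta/(16h)$. Proposition 4.3 then halves the bound $\delta$ using $O(d\,t^{-1}\log(dh/\delta))$ further rounds. Summing over $\delta=h,h/2,\dots$ proves the theorem. ∎

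## 6 Concluding Remarks

Smoothness relative to a log-determinant kernel shows that unbounded interaction can be approximated by polynomially many rounds, both for LOCC and for information complexity. For LOCC, this determines the complexity of optimizing over all protocols.

We have not determined the best exponents. For a fixed function, Theorem 5.4 gives the rate $O(\log r/r)$, whereas the lower bound of [13] is $\Omega(1/r^2)$. Our hardness proof uses polynomially many states and an inverse-polynomial gap. It leaves open the cases of two states and of constant accuracy.

## Appendix A. Proof for Proposition 3.5

Fix $A\succ0$ and a Hermitian direction $H$. Put $\tilde H=A^{-1/2}HA^{-1/2}$ and $w=\operatorname{tr}[A\mathcal D_{1/2}\sigma]$. We show that
$$\Big|\frac{d^2}{ds^2}\Big|_{s=0}\mathcal SF(A+sH)\Big|\le\frac{C_0\kappa}{t}\,w\,\|\tilde H\|_2^2. \tag{7}$$
By homogeneity, the left side is unchanged when $H$ is replaced by $H-cA$. The proposition then follows from Lemma 3.4(a).

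Choose an eigenbasis in which $A=\operatorname{diag}(\lambda_1,\dots,\lambda_d)$ with $\lambda_1\ge\dots\ge\lambda_d$. In the classical case this is a permutation of coordinates. In both cases the law of $Z$ is unchanged. For small $s$, take the Cholesky factorization $\mathbb I+s\tilde H=R_s^\dagger R_s$, with $R_s$ upper triangular and of positive diagonal. At $s=0$,
$$R'+R'^\dagger=\tilde H,\qquad R''+R''^\dagger=-2R'^\dagger R' .$$
Both derivatives are triangular with real diagonal, so $\|R'\|_2\le\|\tilde H\|_2$ and $\|R''\|_2\le2\|\tilde H\|_2^2$.

Let $M_s=A^{-1/2}R_s^{-1}A^{1/2}$. Then $A+sH=(M_s^{-1})^\dagger AM_s^{-1}$. The conjugation multiplies entry $(i,j)$ by $\sqrt{\lambda_j/\lambda_i}$, which is at most one for $i\le j$. The derivatives $X=M_0'$ and $Y=M_0''$ therefore satisfy
$$\|X\|_2\le\|\tilde H\|_2,\qquad\|Y\|_2\le4\|\tilde H\|_2^2. \tag{8}$$

Put $\alpha=\sqrt{1-t}$ and $v=t/\kappa$. Then $\mathcal SF(A+sH)=\int F(z^\dagger Az)\,q_s(z)\,dz$, where $q_s$ is the density of $M_s^{-1}Z$. Up to a constant independent of $s$, it equals
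$$|\det M_s|^{2\kappa}\exp\big(-\|M_sz-\alpha\mathbb I\|_2^2/v\big).$$
Since $F(z^\dagger Az)$ grows at most quadratically, we may differentiate under the integral. At $s=0$,
$$\frac{q''}{q}=\ell_X^2+\ell_Y-2\kappa\operatorname{Re}\operatorname{tr}[X^2]-\frac2v\|Xz\|_2^2,$$
where $\ell_X=2\kappa\operatorname{Re}\operatorname{tr}X-\frac2v\operatorname{Re}\langle z-\alpha\mathbb I,Xz\rangle$ and $\ell_Y$ is defined likewise. Substituting $z=Z$ gives
$$\ell_X=-\frac{2\alpha}{\sqrt v}\operatorname{Re}\langle G,X\rangle-2\operatorname{Re}\big(\langle G,XG\rangle-\kappa\operatorname{tr}X\big).$$

Direct Gaussian computations give
$$\mathbb E|\langle G,X\rangle|^2=\mathbb E\|XZ\|_2^2=\|X\|_2^2,\qquad \mathbb E|\langle G,XG\rangle-\kappa\operatorname{tr}X|^2=\kappa\|X\|_2^2 .$$
As $\kappa\le1/v$, we obtain $\|\ell_X\|_{L^2}\le4\|X\|_2/\sqrt v$, and similarly for $Y$.

By Gaussian hypercontractivity [18] and Hölder's inequality, a real polynomial $P$ of degree at most two in Gaussian variables satisfies $\|P\|_{L^4}\le3\|P\|_{L^2}\le27\|P\|_{L^1}$. Together with (8), this gives $\|q''/q\|_{L^2}=O(\|\tilde H\|_2^2/v)$. It also gives
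$$\|F(Z^\dagger AZ)\|_{L^2}\le9\,\mathbb E\operatorname{tr}[Z^\dagger AZ\sigma]\le18w,$$
because $\mathbb EZ\sigma Z^\dagger\preceq2\mathcal D_{1/2}\sigma$. The Cauchy–Schwarz inequality now proves (7). ∎

## Appendix B. Proof for Proposition 5.2

### B.1 The Game

Every language in PSPACE has a public-coin interactive proof with perfect completeness [19]. After padding and adding dummy moves, this can be stated as follows. Let $\mathcal Z=\{0,1\}\times\{\pm1\}$. From an instance we can compute a Boolean circuit $\Gamma$ on transcripts $z=(z_1,\dots,z_n)\in\mathcal Z^n$, where $z_j=(p_j,s_j)$. Define $\omega_n=\Gamma$ and
$$\omega_j(z_{\le j})=\max_{p}\tfrac12\sum_{s=\pm1}\omega_{j+1}(z_{\le j},(p,s)).$$
Then $\omega_0=1$ for yes-instances and $\omega_0\le1/2$ for no-instances.

Alice owns the odd steps and Bob owns the even steps. Fix an arbitrary $z_0\in\mathcal Z$. For $y\in\mathcal Z$, $p\in\{0,1\}$ and $s=\pm1$, define functions of the transcript by
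$$v_{j,y,p}=s_j\,\mathbf 1[z_{j-1}=y,\ p_j=p],\qquad g_{j,(p,s)}=1-s\sum_yv_{j,y,p}.$$
Observe that $g_{j,y}=0$ if $z_j=y$, and that $g_{j,y}\ge1$ otherwise. In particular,
$$v_{j+1,y,p}\;g_{j,y}=0. \tag{9}$$
This identity will force the steps to be played in order.

Let $\mathcal F_j$ be the indexed family of all functions $1\pm v_{j,y,p}$ and $g_{j,y}$. They take values in $\{0,1,2\}$ and average to one over $s_j$. The family is closed under $f\mapsto2-f$. Let $\mathcal F_A$ and $\mathcal F_B$ be the unions of these families over Alice's and Bob's steps.

### B.2 The Cost Operator

Take a NAND circuit with wires $b_1,\dots,b_N\in\{0,1\}$ whose inputs encode $z$ and whose last wire is $\Gamma(z)$. For each $f\in\mathcal F_A\cup\mathcal F_B$, include two wires $b_{f,1}$ and $b_{f,2}$ whose sum is $f(z)$.

Alice's input has basis $|0\rangle,\dots,|N\rangle$ together with $|f\rangle$ for $f\in\mathcal F_A$. Her output has basis $|0\rangle,\dots,|N\rangle$ together with $|f,e\rangle$ for $e=1,2$, padded to a power of two. For a transcript $z$, her intended Kraus operator is a multiple of
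$$K_z=|0\rangle\langle0|+\sum_{i=1}^N(2b_i-1)|i\rangle\langle i|+\sum_{f,e}b_{f,e}\,|f,e\rangle\langle f| .$$
The matrix $K_z^\dagger K_z$ is diagonal, with entry $f(z)$ at $|f\rangle$ and ones elsewhere. Bob's spaces and operators $K'_z$ are defined in the same way from $\mathcal F_B$.

For arbitrary operators $K$ and $K'$, write formally $x_i=\frac12(1+K_{ii}/K_{00})$ and $x_i'=\frac12(1+K'_{ii}/K'_{00})$. Consider the following residuals:

- $x_i-x_i'$ and $x_i(1-x_i')$ for each wire $i$;
- $x_k-1+x_ix_j'$ for each gate $b_k=\mathrm{NAND}(b_i,b_j)$, and also $x_N-1$;
- $K_{(f,e),f}/K_{00}-x_{f,e}$ for $f\in\mathcal F_A$, and the analogous terms for Bob.

After multiplication by $K_{00}K'_{00}$, each residual is a bilinear form in $(K,K')$. Add the forms $K_{a0}K'_{b0}$ for all output indices $(a,b)\ne(0,0)$. Let $c(K,K')$ be the sum of the squared moduli of all these forms. This defines a rational $Q\succeq0$ of polynomial size and trace, such that $\operatorname{tr}[QJ(\mathcal N)]$ is the sum of $c(K,K')$ over the product Kraus operators of $\mathcal N$.

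### B.3 Completeness

Suppose $\omega_0=1$. At step $j$, the owner chooses a winning move $p_j$ and performs a diagonal measurement with outcome $s_j=\pm1$. Its effect is $f(z_{\le j})/2$ at $|f\rangle$ for $f\in\mathcal F_j$, and $1/2$ elsewhere. After $n$ steps, the accumulated effects are multiples of $K_z^\dagger K_z$ and $K_z'^\dagger K'_z$, with $\Gamma(z)=1$. The corresponding multiples of $K_z$ and $K'_z$ have cost zero.

### B.4 Soundness

Let $\beta=c_0/n^2$ for a small absolute constant $c_0$. Put $\gamma=\beta^3/n^2$ and $\theta=\gamma^3$. Suppose that a finite protocol has cost at most $\theta$. We show that $\omega_0>1/2$.

After adding two rounds, we may assume that each leaf has a single pair of Kraus operators $(K,K')$. Write the labels as $(A,B)$. All probabilities below refer to the random path followed on input $|0\rangle|0\rangle$, which visits a node with probability $A_{00}B_{00}$.

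*Step 1: Most leaves encode accepting transcripts.* Call a leaf good if $c(K,K')\le\gamma^2A_{00}B_{00}$. A leaf is good with probability at least $1-\gamma$. At a good leaf, the forms $K_{a0}K'_{b0}$ give $|K_{00}K'_{00}|^2\ge(1-\gamma^2)A_{00}B_{00}$. Hence every residual has modulus at most $2\gamma$.

It follows that $x_i$ and $x_i'$ are within $O(\gamma)$ of a common bit, and that these bits satisfy every gate. They define a transcript $z$ with $\Gamma(z)=1$. At the other leaves, define $z$ arbitrarily.

At each node, put $X_f=A_{ff}/A_{00}$ for $f\in\mathcal F_A$, and $X_f=B_{ff}/B_{00}$ for $f\in\mathcal F_B$. Put $X_{\mathbf 1}=1$ for the constant function. The variable $X_f$ changes only when its owner speaks. At a good leaf, $|K_{00}|^2\ge(1-\gamma^2)A_{00}$ and $A_{ff}\ge\sum_e|K_{(f,e),f}|^2$, and similarly for Bob. Therefore $X_f\ge f(z)-O(\gamma)$ there.

*Step 2: The ratios track conditional expectations.* Let $f\in\mathcal F_A\cup\{\mathbf 1\}$ and $g\in\mathcal F_B\cup\{\mathbf 1\}$. Products of diagonal entries of $A$ and $B$ are additive over children. Dropping children of probability zero, we see that $X_fX_g$ is a supermartingale. So is the process defined at nodes $u$ by
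$$D_{f,g}(u)=X_f(u)X_g(u)-\mathbb E[f(z)g(z)\mid u].$$

Its negative part is a submartingale, with expectation $O(\gamma)$ at the leaves by Step 1. The four processes obtained from $f$ or $2-f$, and from $g$ or $2-g$, sum to zero at the root. At any stopping time, their positive parts therefore have total expectation at most that of their negative parts. Thus $\mathbb E|D_{f,g}|=O(\gamma)$ at every stopping time.

Let $\Omega$ be the event that $|D_{f,g}|\le\beta^2$ along the whole path for all $O(n^2)$ pairs. Stopping at the first violation and taking a union bound gives $\mathbb P(\Omega^c)=O(n^2\gamma/\beta^2)=O(\beta)$.

*Step 3: The steps are played in order.* Let $\tau_0$ be the root. For $j\ge1$, let $\tau_j$ be the first node at which $X_{g_{j,y}}\le\beta$ for some $y$, and let $\hat z_j$ be the first such $y$. If there is no such node, let $\tau_j$ be the leaf and give $\hat z_j$ a fixed value.

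On $\Omega$ such a node exists, because $X_{g_{j,z_j}}\le\beta^2$ at the leaf. It is entered by a message from the owner of step $j$. Conditioning at $\tau_j$ gives
$$\mathbb P(z_j\ne\hat z_j)\le\mathbb E\,g_{j,\hat z_j}(z)=O(\beta). \tag{10}$$

For $1\le j<n$, take $f=1+v_{j+1,y,p}$ and $g=g_{j,y}$. These have different owners, and $fg=g$ by (9). On $\Omega$ we therefore have $|X_f-1|\,X_g\le2\beta^2$. Strictly before $\tau_j$ we have $X_g>\beta$, so $|X_f-1|\le2\beta$. The message entering $\tau_j$ does not change $X_f$. Hence, on $\Omega$,
$$\big|\mathbb E[v_{j+1,y,p}\mid u]\big|\le3\beta\quad\text{for all }u\text{ up to and including }\tau_j. \tag{11}$$
For $j=0$, this follows directly from $X_f=1$ at the root. By (11), every $X_{g_{j+1,y}}$ is at least $1-13\beta$ at these nodes. It follows that $\tau_0<\tau_1<\dots<\tau_n$ on $\Omega$.

*Step 4: Comparison with the game value.* By the definition of $\omega_j$, there are functions $\phi_p$ with $|\phi_p|\le1/2$ such that
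$$\omega_{j+1}(z_{\le j+1})\le\omega_j(z_{\le j})+\sum_{y,p}\phi_p(z_{\le j})\,v_{j+1,y,p}(z).$$
Let $\zeta=(\hat z_1,\dots,\hat z_j)$ if $\tau_i\le\tau_j$ for all $i\le j$, and let $\zeta$ take a fixed value otherwise. Then $\zeta$ is determined at $\tau_j$. By (10) and Step 3, it equals $z_{\le j}$ except with probability $O(n\beta)$.

Replace $z_{\le j}$ by $\zeta$ inside $\phi_p$, condition at $\tau_j$, and apply (11). This gives $\mathbb E\,\omega_{j+1}\le\mathbb E\,\omega_j+O(n\beta)$. Summing over $j$,
$$1-\gamma\le\mathbb E\,\Gamma(z)\le\omega_0+O(n^2\beta).$$
For small enough $c_0$, this forces $\omega_0>1/2$. ∎

For Remark 5.3, take $\Gamma\equiv1$. The circuit and the local dimensions then have size $O(n)$, and Section B.3 gives a channel of cost zero. By Step 3, any protocol of cost at most $\theta$ has at least $n-2$ rounds. The cost is Lipschitz in the diamond norm with a polynomial constant, which proves the remark.
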